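\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\va}{\varphi}
\newcommand{\ppp}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ooo}{\overline}
\newcommand{\OOO}{\Omega}
\newcommand{\jj}{\langle j\rangle}
\newcommand{\supp}{\mathrm{supp}\,}
\allowdisplaybreaks

\title[Systems with variable diffusion matrices]
{Determination of states and null controllability for systems with variable
diffusion matrices: the sharp Gevrey class in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider diffusion systems in a bounded domain of $\R^d$ whose principal
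parts are coupled by a matrix $A(x,t)$. The matrix need not be symmetric or
diagonalizable, and it may be merely bounded in $x$. We first prove Lipschitz
stability for the determination of a solution from its values in an arbitrary
subdomain, if the coefficients have Gevrey order at most $3/2$ in time, or at
most $2$ when $d=1$. In the parabolic case this gives null controllability in
any time. Next we show that both orders are optimal. For every larger order
there is a system without lower-order terms, with $A$ uniformly close to the
identity, that has a non-zero solution with compact support in $x$.
\end{abstract}

\maketitle

\section{Introduction}

The heat equation is null controllable from any open set, by Fursikov and
Imanuvilov \cite{FI} and Lebeau and Robbiano \cite{LR}. Much work has gone into
extending this to systems; see the survey by Ammar-Khodja, Benabdallah,
Gonz\'alez-Burgos and de Teresa \cite{ABGT}.

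Let $\OOO\subset\R^d$ be a bounded connected open set with smooth boundary, let
$\omega\subset\OOO$ be open and non-empty, and put $Q:=\OOO\times(0,T)$.
A controlled system with cross-diffusion can be written as
\begin{equation}\label{control}
\left\{\begin{array}{l}
\ppp_ty=\Delta(Ay)+\sum_{i=1}^d\ppp_i(A_iy)+A_0y+1_\omega v\quad\mbox{in }Q,\\
y=0\ \mbox{ on }\ppp\OOO\times(0,T),\qquad y(\cdot,0)=y_0 .
\end{array}\right.
\end{equation}
Here $y$ and $v$ take values in $\R^n$, and $A,A_0,\dots,A_d$ are real
$n\times n$ matrices depending on $(x,t)$. The principal part
$\mathrm{div}(A\nabla y)$ is of this form when $A$ is Lipschitz in $x$.
After a reversal of time and a renaming of the coefficients, the adjoint system is
\begin{equation}\label{sys}
\left\{\begin{array}{l}
Pu:=\ppp_tu-A\Delta u-\sum_{i=1}^dA_i\ppp_iu-A_0u=0\quad\mbox{in }Q,\\
u=0\ \mbox{ on }\ppp\OOO\times(0,T).
\end{array}\right.
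\end{equation}
We study two problems.

\noindent{\bf (i) Determination of state:} {\it estimate a solution $u$ of
\eqref{sys} by its values in $\omega\times(0,T)$.}

\noindent{\bf (ii) Null controllability:} {\it given $y_0$, find $v$ such that
the solution of \eqref{control} vanishes at $t=T$.}

If $A$ is diagonal, both reduce to scalar Carleman estimates.
Fern\'andez-Cara, Gonz\'alez-Burgos and de Teresa \cite{FGT} solved (ii) for
bounded potentials and a constant matrix $A$ whose Jordan blocks have size at
most four, and they described their hypotheses as possibly technical. Larger
blocks have been treated when the coefficients do not depend on $x$: see Lissy
and Zuazua \cite{LZ}, Agbo Bidi, Liard and Lissy \cite{ALL}, and Chen and
Le Balc'h \cite{CL}, who allow measurable observation sets. For coefficients
depending on $x$, Escauriaza, Montaner and Zhang \cite{EMZ} require analyticity
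in $x$ and $t$, and L\'eautaud \cite{Le} treats weak perturbations of
self-adjoint operators.

As far as we know, (i) and (ii) have remained open for a general variable
matrix $A$. This is so even if $A$ is smooth and independent of $t$, and even for
a constant Jordan block of size five with a smooth potential $A_0(x)$. We show
that no condition on the Jordan structure is needed. What decides the answer for
general $A$ is the regularity in time, and we find the exact threshold.

Let $H^{2,1}(Q):=L^2(0,T;H^2(\OOO))\cap H^1(0,T;L^2(\OOO))$. For $\sigma\ge1$,
an interval $I$ and a Banach space $X$, the Gevrey class $G^\sigma(I;X)$
consists of all $F\in C^\infty(I;X)$ such that, for some $K\ge1$,
\begin{equation}\label{gevrey}
\sup_{t\in I}\Vert\ppp_t^kF(t)\Vert_X\le K^{k+1}(k!)^\sigma,\qquad k=0,1,2,\dots
\end{equation}
For a Banach algebra $X$, this class is closed under products and under taking
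inverses that are uniformly bounded. This follows from Leibniz' rule by induction.
We assume
\begin{equation}\label{H1}
A,A_0,\dots,A_d\in G^\sigma([0,T];L^\infty(\OOO)),
\end{equation}
and that there are a symmetric matrix $S\in C^1(\ooo Q)$ and a constant $\chi>0$ with
\begin{equation}\label{H2}
S(x,t)A(x,t)\xi\cdot\xi\ge\chi|\xi|^2\qquad
\mbox{for a.e. $(x,t)\in Q$ and all $\xi\in\R^n$}.
\end{equation}
The system is called {\it parabolic} if $S$ can be chosen positive definite on
$\ooo Q$.

Condition \eqref{H2} holds with $S=I$ for every bounded measurable $A$ with
$A\xi\cdot\xi\ge\chi|\xi|^2$. It also holds for every $A\in C(\ooo Q)$ having no
eigenvalue on the imaginary axis. Indeed, Lyapunov's theorem on the two spectral
subspaces gives a matrix $S$ at each point, and a partition of unity joins these
matrices. If all eigenvalues have positive real part, the resulting $S$ is
positive definite.

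Throughout we set
$$
\beta:=\left\{\begin{array}{ll}3/2,& d\ge2,\\ 2,& d=1,\end{array}\right.
\qquad
\gamma:=\frac1{\beta-1}=\left\{\begin{array}{ll}2,& d\ge2,\\ 1,& d=1.\end{array}\right.
$$
Our first result concerns problem (i).

\begin{thm}[Lipschitz stability]\label{t1}
Assume \eqref{H2}, and \eqref{H1} with $\sigma\le\beta$. Then there is $C>0$ such that
$$
\Vert u\Vert_{H^{2,1}(\OOO\times(\ep,T-\ep))}
\le\exp(C\ep^{-\gamma})\,\Vert u\Vert_{L^2(\omega\times(0,T))}
$$
for all $0<\ep\le\min\{1,T/3\}$ and all $u\in H^{2,1}(Q)$ satisfying
\eqref{sys}. The constant $C$ depends only on $\OOO,\omega,n,\chi$,
$\Vert S\Vert_{C^1(\ooo Q)}$ and the constant $K$ of the coefficients.
\end{thm}

No a priori bound on $u$ is assumed. Since $S$ may be indefinite, the theorem
covers forward-backward systems with second-order coupling in every equation.
Coefficients independent of $t$ satisfy \eqref{H1} as soon as they are bounded.

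The second result shows that $\beta$ cannot be increased, whatever finite
smoothness in $x$ is imposed. We write $C^m_b$ for the $C^m$ functions with
bounded derivatives up to order $m$.

\begin{thm}[optimality of the Gevrey order]\label{t2}
Let $\sigma>\beta$, $\ep>0$ and $m\in\N\cup\{0\}$, and let $U\subset\R^d$ be an
open ball. Then there are $n\in\N$, a real $n\times n$ matrix
$A\in G^\sigma(\R;C^m_b(\R^d))$ with $|A-I|\le\ep$, and
$u\in C^\infty(\R^d\times\R;\R^n)$ such that
$$
\ppp_tu=A\Delta u\ \mbox{ in }\R^d\times\R,\qquad
\emptyset\ne\supp u(\cdot,t)\subset U\ \mbox{ for all }t\in\R .
$$
For $m=0$ one can take $n=8$.
\end{thm}

Together they answer problem (ii). Solutions of \eqref{control} are defined by
transposition in Section \ref{S4}.

\begin{thm}[null controllability]\label{t3}
{\rm(a)} Let \eqref{control} be parabolic and let \eqref{H1} hold with
$\sigma\le\beta$. Then for each $y_0\in H^{-1}(\OOO)$ there is a control $v$
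such that $y(\cdot,T)=0$ and
$$
\Vert v\Vert_{L^2(\omega\times(0,T))}\le
\exp\bigl(C(1+T^{-\gamma})\bigr)\Vert y_0\Vert_{H^{-1}(\OOO)},
$$
where $C$ depends only on the quantities listed in Theorem \ref{t1}.

{\rm(b)} Let $\sigma>\beta$ and $\OOO\setminus\ooo\omega\ne\emptyset$. Then
there is a parabolic system \eqref{control} satisfying \eqref{H1}, with
$A_0=\dots=A_d=0$, which is neither null controllable nor approximately
controllable. Its matrix has the properties stated in Theorem \ref{t2}.
\end{thm}

In particular, for each $n\ge8$ and $\OOO\setminus\ooo\omega\ne\emptyset$, all
parabolic systems of class $G^\sigma$ are null controllable if and only if
$\sigma\le\beta$. The controls act in all $n$ equations. We do not determine the
least $n$ for which (b) holds, nor whether the exponent $\gamma=2$ is optimal
when $d\ge2$.

Our starting point is the treatment of mean field games by Imanuvilov, Liu and
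Yamamoto \cite{ILY}. Their argument has two features that we use.
\begin{itemize}
\item A scalar Carleman estimate is applied to each equation separately, and the
direction of time in that equation plays no role.
\item The unknowns and their first time derivatives carry different powers of the
large parameter $s$. A triangular coupling of the principal parts is then absorbed.
\end{itemize}
System \eqref{sys} has no triangular structure, but the chain of its time
derivatives $u_k=\ppp_t^ku$ has one: the equation for $\Delta u_k$ involves only
$u_0,\dots,u_{k+1}$. We give $u_k$ a weight proportional to $s^{-\beta k}$ and
carry the absorption through $N$ levels, with $N$ proportional to $s$. The term
left at the last level has size $(CN^\sigma s^{-\beta})^N$, which explains the
condition $\sigma\le\beta$.

Several other ingredients are known. Analytic or Gevrey regularity in time has
been used for unique continuation by Tataru \cite{Ta} and by Filippas, Laurent
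and L\'eautaud \cite{FLL}. The role of the order $2$ for the one-dimensional heat
equation is classical; see Guo and Littman \cite{GL}. The passage from a H\"older
estimate to a Lipschitz estimate adapts the iteration of Miller \cite{Mi} and of
Phung and Wang \cite{PW}. Theorem \ref{t2} follows the scheme of Pli\'s \cite{Pl},
in which modes of increasing frequency take over from one another. The scaling of
a single mode is that of Meshkov \cite{Me}, which Duyckaerts, Zhang and Zuazua
\cite{DZZ} brought into control theory.

Section \ref{S2} contains the Carleman estimate for the chain of time derivatives
and the proof of Theorem \ref{t1}. Theorems \ref{t2} and \ref{t3} are proved in
Sections \ref{S3} and \ref{S4}. A regularity lemma used in Section \ref{S2} is
proved in Section \ref{S5}.

\section{Carleman estimate for the time derivatives and the proof of
Theorem \ref{t1}}\label{S2}

Since $G^\sigma\subset G^\beta$, we may take $\sigma=\beta$. In Sections
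\ref{S2}, \ref{S4} and \ref{S5}, constants depend only on the quantities listed
in Theorem \ref{t1} unless stated otherwise. By \eqref{H2}, $B:=A^{-1}$ is
bounded. Hence the equation in \eqref{sys} can be written as
\begin{equation}\label{Bform}
\Delta u=B\ppp_tu+\sum_{i=1}^dB_i\ppp_iu+B_0u .
\end{equation}
After enlarging $K$, the matrices $B,B_0,\dots,B_d$ satisfy \eqref{gevrey}.
We will use that, for $0\le j\le k$,
\begin{equation}\label{binom}
\binom kj(j!)^\beta\le\left(\frac{k!}{(k-j)!}\right)^\beta\le k^{\beta j}.
\end{equation}
Fix an open ball $\omega_0$ with $\ooo{\omega_0}\subset\omega$.

\begin{lem}\label{carl}
There are $\alpha\in C^\infty(\ooo\OOO)$, $s_0\ge1$ and $C>0$ such that
\begin{align*}
&s^\beta\Vert e^{s\alpha}w\Vert_{L^2(\OOO)}
+s^{\beta-1}\Vert e^{s\alpha}\nabla w\Vert_{L^2(\OOO)}\\
&\quad\le C\left(\Vert e^{s\alpha}\Delta w\Vert_{L^2(\OOO)}
+s^\beta\Vert e^{s\alpha}w\Vert_{L^2(\omega_0)}
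+s^{\beta-1}\Vert e^{s\alpha}\nabla w\Vert_{L^2(\omega_0)}\right)
\end{align*}
for all $s\ge s_0$ and $w\in H^2(\OOO)\cap H^1_0(\OOO)$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{carl}.}
For $d\ge2$ this is the global elliptic Carleman estimate with the weight of
Fursikov and Imanuvilov; see \cite{FI} and \cite[Chapter 3]{LLR}.

For $d=1$, let $x_0$ be the center of $\omega_0$ and $\alpha(x)=-(x-x_0)^2$.
For $f\in H^1(\OOO)$, the signs of $\alpha'$ at the endpoints give
$\int_\OOO(\alpha'f^2e^{2s\alpha})'dx\le0$. Hence
$$
s\int_\OOO(\alpha')^2f^2e^{2s\alpha}dx\le
\int_\OOO(f^2+|\alpha'ff'|)e^{2s\alpha}dx .
$$
Since $|\alpha'|$ is bounded below outside $\omega_0$, for large $s$ we get
$$
s\Vert e^{s\alpha}f\Vert_{L^2(\OOO)}\le C\Vert e^{s\alpha}f'\Vert_{L^2(\OOO)}
+Cs\Vert e^{s\alpha}f\Vert_{L^2(\omega_0)} .
$$
Apply this to $f=w$ and to $f=w'$. $\blacksquare$

For an open interval $J$ and $\delta>0$, let
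$J^\delta:=\{t;\ \mathrm{dist}(t,J)<\delta\}$. The next lemma is proved in
Section \ref{S5}. It is essential that $R$ does not depend on $\delta$.

\begin{lem}\label{reg}
Let $u\in H^{2,1}(Q)$ satisfy \eqref{sys}. Then
$u\in C^\infty((0,T);H^2(\OOO)\cap H^1_0(\OOO))$. There is $R\ge1$ such that
$$
\Vert\ppp_t^ku\Vert_{L^2(J;H^2(\OOO))}\le
R^{k+1}(k!)^\beta\exp(\delta^{-\gamma})\Vert u\Vert_{L^2(\OOO\times J^\delta)}
$$
for all $k\ge0$, whenever $0<\delta\le1$ and $\ooo{J^\delta}\subset(0,T)$.
\end{lem}

We also need an interpolation inequality whose constant grows only exponentially
with the order.

\begin{lem}\label{interp}
There is an absolute constant $C_0\ge1$ with the following property. Let $H$ be a
Hilbert space, $N\in\N$, $\rho>0$, and let $J$ be a bounded interval with
$|J|\ge N/\rho$. Then every $g\in H^N(J;H)$ satisfies
$$
\sum_{k=0}^{N-1}\rho^{-k}\Vert g^{(k)}\Vert_{L^2(J;H)}\le
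C_0^N\left(\Vert g\Vert_{L^2(J;H)}+\rho^{-N}\Vert g^{(N)}\Vert_{L^2(J;H)}\right).
$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{interp}.}
It suffices to bound each term of the sum. By subdividing $J$ and adding squares,
we may assume that $\ell:=|J|$ lies in $[N/\rho,2N/\rho]$. Let $p$ be the Taylor
polynomial of $g$ of degree $N-1$ at an endpoint. With norms in $L^2(J;H)$,
Taylor's formula and Young's inequality give, for $0\le k<N$,
$$
\rho^{-k}\Vert(g-p)^{(k)}\Vert\le
\frac{(\rho\ell)^{N-k}}{(N-k)!}\rho^{-N}\Vert g^{(N)}\Vert
\le e^{2N}\rho^{-N}\Vert g^{(N)}\Vert .
$$
The Legendre polynomial of degree $i$ is bounded by $7^i$ on
$\{\zeta\in\C;\,|\zeta|\le3\}$. Expanding $p$ in Legendre polynomials adapted to
$J$, we obtain $\Vert p(\zeta)\Vert_H\le C^N\ell^{-1/2}\Vert p\Vert$ for complex
$\zeta$ within distance $\ell$ of $J$. Cauchy's inequality yields
$$
\rho^{-k}\Vert p^{(k)}\Vert\le C^Nk!(\rho\ell)^{-k}\Vert p\Vert\le C^N\Vert p\Vert .
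$$
Finally $\Vert p\Vert\le\Vert g\Vert+\Vert g-p\Vert$. $\blacksquare$

Let $u$ satisfy \eqref{sys}, let $\ooo J\subset(0,T)$, and let
$\zeta\in C^\infty(\ooo\OOO)$. We set $u_k:=\ppp_t^ku$,
$D:=(\omega_0\cap\supp\zeta)\cup\supp\nabla\zeta$, and
\begin{align*}
E_k&:=s^\beta\Vert\zeta e^{s\alpha}u_k\Vert_{L^2(\OOO\times J)}
+s^{\beta-1}\Vert\zeta e^{s\alpha}\nabla u_k\Vert_{L^2(\OOO\times J)},\\
Z_k&:=\Vert e^{s\alpha}(|u_k|+|\nabla u_k|)\Vert_{L^2(D\times J)} .
\end{align*}

\begin{prop}[Carleman estimate for the chain of time derivatives]\label{chain}
There are $s_1,C_1,C\ge1$, independent of $\zeta$, $J$ and $N$, such that
$$
\sum_{k=0}^{N-1}\rho^{-k}E_k\le\rho^{-N}E_N
+C\Vert\zeta\Vert_{C^2(\ooo\OOO)}\,s^\beta\sum_{k=0}^{N-1}\rho^{-k}Z_k
$$
whenever $N\in\N$, $\rho\ge2KN^\beta$, $s\ge s_1$ and $s^\beta\ge C_1\rho$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{chain}.}
We apply Lemma \ref{carl} to each component of $\zeta u_k(\cdot,t)$ and take the
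$L^2$ norm in $t$. This gives
$$
E_k\le C\Vert\zeta e^{s\alpha}\Delta u_k\Vert_{L^2(\OOO\times J)}
+C\Vert\zeta\Vert_{C^2}s^\beta Z_k .
$$
Differentiating \eqref{Bform} $k$ times and using \eqref{binom}, we have for $k<N$
$$
\Vert\zeta e^{s\alpha}\Delta u_k\Vert_{L^2(\OOO\times J)}\le
C\sum_{j=0}^k(KN^\beta)^j\left(s^{-\beta}E_{k-j+1}+s^{1-\beta}E_{k-j}\right).
$$
Multiply by $\rho^{-k}$ and sum over $k<N$. Since
$(KN^\beta/\rho)^j\le2^{-j}$, we obtain
$$
\sum_{k=0}^{N-1}\rho^{-k}E_k\le
C'(\rho s^{-\beta}+s^{1-\beta})\sum_{k=0}^{N}\rho^{-k}E_k
+C\Vert\zeta\Vert_{C^2}s^\beta\sum_{k=0}^{N-1}\rho^{-k}Z_k
$$
with $C'\ge1$. Take $C_1=4C'$, and $s_1\ge s_0$ with $C's_1^{1-\beta}\le1/4$.
The factor in front of the first sum on the right is then at most $1/2$, and we
absorb its terms with $k<N$. $\blacksquare$

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.}

At the critical order $\sigma=\beta$, the smallness of $\rho^{-N}u_N$ cannot
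compensate for the oscillation of $e^{s\alpha}$ over all of $\OOO$. We therefore
cross the level sets of $\alpha$ in thin layers.

\noindent{\bf First Step: crossing one layer.}

Let $0<\delta\le\min\{1,|J|\}$ and $\ooo{J^\delta}\subset(0,T)$. Put
$M:=R\exp(\delta^{-\gamma})\Vert u\Vert_{L^2(\OOO\times J^\delta)}$.
Lemma \ref{reg} gives
\begin{equation}\label{apriori}
\Vert u_k\Vert_{L^2(J;H^2(\OOO))}\le M R^k(k!)^\beta .
\end{equation}
For measurable $G\subset\OOO$ and $a\in\R$ we write
$$
|f|_G^2:=\int_J\int_G(|f|^2+|\nabla f|^2)\,dxdt,\qquad
G_a:=\omega_0\cup\{x\in\OOO;\ \alpha(x)>a\}.
$$
Set $K_1:=\max\{2K,3C_0R\}$, $C_2:=(C_1K_1)^{1/\beta}$ and $h:=1/(3C_2)$.
For an integer $N\ge N_0:=\delta^{-\gamma}+s_1$ we choose
$$
\rho=K_1N^\beta,\qquad s=C_2N,\qquad\mbox{so that}\quad sh=N/3 .
$$
Then Proposition \ref{chain} applies. Lemma \ref{interp} applies as well, because
$N/\rho\le N^{1-\beta}\le\delta\le|J|$. By \eqref{apriori},
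$\rho^{-k}|u_k|_\OOO\le(3C_0)^{-k}M$ for $k\le N$. Using Lemma \ref{interp} for
$g=(u,\nabla u)|_{G_a}$, we find
\begin{equation}\label{three}
\begin{gathered}
\rho^{-N}|u_N|_\OOO\le e^{-N}M,\qquad\sum_{k<N}\rho^{-k}|u_k|_\OOO\le2M,\\
\sum_{k<N}\rho^{-k}|u_k|_{G_a}\le C_0^N|u|_{G_a}+e^{-N}M .
\end{gathered}
\end{equation}

Fix $\zeta_0\in C_0^\infty((-3,1))$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ near
$[-2,0]$. Take $\zeta=\zeta_0((\alpha-a)/h)$. Its $C^2$ norm is bounded uniformly
in $a$, and $\alpha\le a+h$ on its support. Each point of $D\cap\OOO$ lies in
$G_a$ or in $\{\alpha\le a-2h\}$. Therefore
\begin{align*}
E_0&\ge s^{\beta-1}e^{s(a-h)}|u|_{\{a-h<\alpha\le a\}},\qquad
E_N\le2s^\beta e^{s(a+h)}|u_N|_\OOO,\\
Z_k&\le2e^{s(a+h)}|u_k|_{G_a}+2e^{s(a-2h)}|u_k|_\OOO .
\end{align*}
Inserting these bounds and \eqref{three} into Proposition \ref{chain}, we obtain
$$
|u|_{\{a-h<\alpha\le a\}}\le
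Cs\left(e^{2sh}C_0^N|u|_{G_a}+e^{2sh-N}M+e^{-sh}M\right).
$$
Since $sh=N/3$, there is $C_3>0$ such that
\begin{equation}\label{add}
|u|_{G_{a-h}}\le C\left(e^{C_3N}|u|_{G_a}+e^{-N/4}M\right)
\qquad\mbox{for all integers }N\ge N_0 .
\end{equation}
Note that $|u|_{G_a}\le M$. If $|u|_{G_a}=0$, we let $N\to\infty$. Otherwise we
take the least integer $N\ge N_0+(C_3+1/4)^{-1}\log(M/|u|_{G_a})$. In both cases,
with $\vartheta_0:=1/(4C_3+1)$,
\begin{equation}\label{mult}
|u|_{G_{a-h}}\le\exp(C\delta^{-\gamma})\,|u|_{G_a}^{\vartheta_0}M^{1-\vartheta_0}.
\end{equation}

\noindent{\bf Second Step: a H\"older estimate.}

We have $G_a=\omega_0$ for $a=\max\alpha$, and $G_a=\OOO$ for $a<\min\alpha$.
So a fixed number of applications of \eqref{mult} leads from $\omega_0$ to $\OOO$.
Interpolation in the ball $\omega_0$ and \eqref{apriori} give
$$
|u|_{\omega_0}\le C\mathcal O^{1/2}M^{1/2},\qquad
\mathcal O:=\Vert u\Vert_{L^2(\omega\times(0,T))} .
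$$
Hence there are $\vartheta\in(0,1)$ and $C_4>0$, independent of $J$ and $\delta$, with
\begin{equation}\label{holder}
\Vert u\Vert_{L^2(\OOO\times J)}\le\exp(C_4\delta^{-\gamma})\,
\mathcal O^{\vartheta}\,\Vert u\Vert_{L^2(\OOO\times J^\delta)}^{1-\vartheta}.
\end{equation}

\noindent{\bf Third Step: completion of the proof.}

Choose $q\in(0,1)$ with $(1-\vartheta)q^{-\gamma}<1$. Put
$$
\delta_i:=\tfrac12\ep(1-q)q^i,\qquad J_0:=(\ep/2,T-\ep/2),\qquad
J_{i+1}:=J_i^{\delta_i}.
$$
Then $\ooo{J_i}\subset(0,T)$ for every $i$. Applying \eqref{holder} to
$J_0,\dots,J_{l-1}$, we get
$$
\Vert u\Vert_{L^2(\OOO\times J_0)}\le
\exp\Bigl(C_4\sum_{i=0}^\infty(1-\vartheta)^i\delta_i^{-\gamma}\Bigr)\,
\mathcal O^{1-(1-\vartheta)^l}\,\Vert u\Vert_{L^2(Q)}^{(1-\vartheta)^l}.
$$
The series is at most $C\ep^{-\gamma}$. Letting $l\to\infty$ gives
$\Vert u\Vert_{L^2(\OOO\times J_0)}\le\exp(C\ep^{-\gamma})\mathcal O$.
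The theorem now follows from Lemma \ref{reg} with $J=(\ep,T-\ep)$,
$\delta=\ep/2$ and $k=0,1$. $\blacksquare$

\section{Proof of Theorem \ref{t2}}\label{S3}

We use complex vectors and matrices, and identify $\C^{n/2}$ with $\R^n$ at the
end. We may assume that $\ep$ is small. It is enough to obtain $|A-I|\le C\ep$
with an absolute constant $C$.

\medskip
\noindent{\bf First Step: reduction to a cylinder.}

Let $V\in C^\infty([-1,1])$ and
$$
\Delta_0:=\ppp_r^2+\ppp_\theta^2+V(r),\qquad(r,\theta)\in[-1,1]\times\R/2\pi\Z .
$$

\begin{prop}\label{model}
There are $L\in\N$, with $L=1$ if $m=0$, a complex $4L\times4L$ matrix
$B\in G^\sigma(\R;C^m_b(\R\times\R/2\pi\Z))$ and a smooth $\C^{4L}$-valued function
$Y(r,\theta,t)$ such that
$$
B\,\ppp_tY=\Delta_0Y,\qquad|B-I|\le2\ep,\qquad
Y(\cdot,\cdot,t)\not\equiv0\ \mbox{ for all }t .
$$
For $|r|\ge1$ we have $Y=0$, and $B$ equals one constant matrix $B_\infty$.
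If $d=1$, then $B$ and $Y$ do not depend on $\theta$.
\end{prop}

We first deduce the theorem, with $n=8L$. By translation and parabolic scaling it
suffices to find a solution supported in a fixed compact set of $\R^d$. For $d=1$
take $V=0$, $x=r$, $u=Y$ and $A=B^{-1}$.

For $d\ge2$ we use toroidal coordinates. Write
$x=(\rho\cos\theta,\rho\sin\theta,x')$ with $x'\in\R^{d-2}$, and put $q=(d-2)/2$.
The Laplacian of the hyperbolic half-space $\{(\rho,x');\,\rho>0\}$ is
$\Delta_H=\rho^2(\ppp_\rho^2+\Delta_{x'})-(d-3)\rho\ppp_\rho$. A direct
computation gives
$$
\rho^2\Delta(\rho^{-q}w)=\rho^{-q}(\Delta_H+\ppp_\theta^2+q^2)w .
$$
Let $\tau$ be the hyperbolic distance from $(\rho,x')$ to $(1,0)$. On functions of
$\tau>0$ we have $\Delta_H=\ppp_\tau^2+2q\coth\tau\,\ppp_\tau$. Hence
$$
\Delta_H\bigl((\sinh\tau)^{-q}f(\tau)\bigr)=(\sinh\tau)^{-q}(f''+V_0(\tau)f)
$$
with some $V_0\in C^\infty((0,\infty))$.

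Fix an integer $M\ge1/\ep$. Apply the proposition with
$V(r)=M^{-2}(V_0((r+2)/M)+q^2)$, and set
$$
u(x,t):=(\rho\sinh\tau)^{-q}\,Y(M\tau-2,M\theta,M^2t)
$$
on the compact shell $\{1\le M\tau\le3\}$, with $u=0$ elsewhere. Let
$\widetilde B:=B(M\tau-2,M\theta,M^2t)$ on the shell and $\widetilde B:=B_\infty$
elsewhere. Then $u$ is smooth, $\widetilde B\in G^\sigma(\R;C^m_b(\R^d))$, and
$\rho^2\Delta u=\widetilde B\,\ppp_tu$.

Since $|\log\rho|\le\tau$, there is a smooth function $\widetilde\rho$ which
equals $\rho$ on the shell, equals $1$ where $M\tau\ge4$, and satisfies
$|\widetilde\rho-1|\le C\ep$. The matrix $A:=\widetilde\rho^{\,2}\widetilde B^{-1}$
has the required properties. It remains to prove Proposition \ref{model}.

\medskip
\noindent{\bf Second Step: parameters.}

Choose an integer $\nu\ge3$ so large that
\begin{equation}\label{nu}
\frac b{2\nu-4}\le\sigma,\qquad\mbox{where}\quad
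b:=\left\{\begin{array}{ll}3\nu,&d\ge2,\\4\nu-2,&d=1.\end{array}\right.
\end{equation}
This is possible because the quotient tends to $\beta<\sigma$. Put $L:=mb+1$.
A parameter $\la\ge1$ will be fixed in the last step. Until then, the constants
implied by $\lesssim$ and $\asymp$ may depend on $\nu,L,\ep,V$ and on the order of
differentiation. They do not depend on $\la$ or on the indices $j,l$.

For $j\in\Z$ let
$$
\jj:=1+|j|,\qquad r_j:=j/\jj,\qquad I_j:=[r_{j-1},r_{j+1}].
$$
Then $r_{j+1}-r_j\asymp\jj^{-2}$, and $1-r^2\asymp\jj^{-1}$ on $I_j$. Define
$$
\va(r):=(1-r^2)^{2-2\nu},\qquad\kappa_j:=\va'(r_j),\qquad
\va_j(r):=\va(r)+\jj^{2\nu}(r-r_j)^2 .
$$
We have $\kappa_0=0$ and $|\kappa_j|\asymp\jj^{2\nu-1}$ for $j\ne0$. On $I_j$,
\begin{equation}\label{phi}
|\ppp_r^i\va_j|\lesssim\jj^{2\nu-2+i}\quad(i\ge1),\qquad
|\va_j'-\kappa_j|\lesssim\jj^{2\nu-2}.
\end{equation}
Next set $\eta_j:=\jj^{\nu+1}$ if $d\ge2$, and $\eta_j:=(\la+\kappa_j^2)^{1/2}$ if
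$d=1$. In both cases let
$$
z_j:=-\la+2\mathrm i\kappa_j\eta_j,\qquad\Phi_j(r):=\va_j(r)+\mathrm i\eta_jr,\qquad
\Lambda_j:=\jj^{2\nu-1}+\eta_j .
$$
All the $z_j$ have the same real part, and
\begin{equation}\label{z}
|z_j|\asymp\la+\jj^b,\qquad|\Phi_j'|\lesssim\Lambda_j\ \mbox{ on }I_j,\qquad
\Lambda_j\jj^\nu\lesssim|z_j|^{1-1/b}.
\end{equation}
For the last inequality, note that $\Lambda_j\jj^\nu\lesssim\jj^{b-1}$ if $d\ge2$.
If $d=1$, then $\Lambda_j\lesssim|z_j|^{1/2}$ and $\nu\le b/2-1$.

\medskip
\noindent{\bf Third Step: one mode.}

Fix $g\in C_0^\infty((-1,1))$ with $0\le g\le1$ and $g=1$ on $[-1/2,1/2]$. Put
$$
g_{jl}(r):=g\bigl(\jj^\nu(r-r_j)-l\bigr).
$$
We use those $l\in\Z$ for which $I_{jl}:=I_j\cap\supp g_{jl}$ is non-empty, and we
pick a point $r_{jl}\in I_{jl}$. Let $k_{jl}$ be the integer part of
$(\la+\va_j'(r_{jl})^2)^{1/2}$ if $d\ge2$, and $k_{jl}:=0$ if $d=1$. Let
$\mathbf e_l$ be $(1,0)$ for even $l$ and $(0,1)$ for odd $l$. Define
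$$
W_j(r,\theta):=e^{-\Phi_j(r)}\sum_lg_{jl}(r)e^{\mathrm ik_{jl}\theta}\mathbf e_l\in\C^2,
\qquad r\in I_j .
$$
Functions $g_{jl}$ with different $l$ of the same parity have disjoint supports.
Hence
\begin{equation}\label{W}
|W_j|^2=e^{-2\va_j}\sum_lg_{jl}^2,\qquad1\le\sum_lg_{jl}^2\le2\quad\mbox{on }I_j .
\end{equation}

We claim that
\begin{equation}\label{eik}
|(\Phi_j')^2-k_{jl}^2-z_j|\lesssim|z_j|^{1-1/b}\qquad\mbox{on }I_{jl}.
\end{equation}
If $d=1$, then $z_j=(\kappa_j+\mathrm i\eta_j)^2$. By \eqref{phi}, the left side is
$\lesssim\jj^{2\nu-2}\Lambda_j\lesssim|z_j|^{1-1/b}$. If $d\ge2$, then
$$
(\Phi_j')^2-k_{jl}^2-z_j=\bigl(\la+(\va_j')^2-k_{jl}^2\bigr)-\eta_j^2
+2\mathrm i\eta_j(\va_j'-\kappa_j).
$$
The last two terms are $\lesssim\jj^{3\nu-1}$. On $I_{jl}$, the function
$(\va_j')^2$ varies by $\lesssim\jj^{2\nu-1}\jj^{2\nu}\jj^{-\nu}=\jj^{3\nu-1}$.
Taking the integer part costs $\lesssim\la^{1/2}+\jj^{2\nu-1}$. This proves
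\eqref{eik}.

For a function $f(r)$ we have
$$
(\Delta_0-z_j)\bigl(e^{-\Phi_j+\mathrm ik_{jl}\theta}f\bigr)
=e^{-\Phi_j+\mathrm ik_{jl}\theta}\bigl(f''-2\Phi_j'f'+q_{jl}f\bigr),
$$
where $q_{jl}:=(\Phi_j')^2-k_{jl}^2-z_j-\Phi_j''+V$. For $i\ge1$, \eqref{phi} gives
$|\ppp_r^i\Phi_j'|\lesssim\jj^{2\nu-1+i}$, and $2\nu-1+i\le\nu(i+1)$. Together with
\eqref{z} and \eqref{eik}, this shows that on $I_{jl}$, for all $i\ge0$,
\begin{equation}\label{coef}
|\ppp_r^iq_{jl}|+\jj^\nu|\ppp_r^i\Phi_j'|+\jj^{\nu(i+2)}
\lesssim|z_j|^{1-1/b}\jj^{\nu i}.
\end{equation}

Now put
$$
W_j^p:=(\ep z_j)^{-p}(\Delta_0-z_j)^pW_j,\qquad0\le p\le L .
$$
By induction on $p$ and \eqref{coef},
$W_j^p=e^{-\Phi_j}\sum_lg^p_{jl}(r)e^{\mathrm ik_{jl}\theta}\mathbf e_l$ on $I_j$, where
$g^p_{jl}$ vanishes outside $I_{jl}$ and
$$
|\ppp_r^ig^p_{jl}|\lesssim|z_j|^{-p/b}\jj^{\nu i}.
$$
Thus each $r$-derivative of $W_j^p$ costs at most a factor $C\Lambda_j$, and each
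$\theta$-derivative at most a factor $C|z_j|$. In particular, by \eqref{W}, for
every multi-index $\mu$ in $(r,\theta)$ we have on $I_j$
\begin{equation}\label{Wp}
|\ppp^\mu W_j^p|\lesssim|z_j|^{|\mu|-p/b}e^{-\va_j},\qquad
\bigl|\ppp^\mu(|W_j|^{-2}\ooo{W_j})\bigr|\lesssim|z_j|^{|\mu|}e^{\va_j}.
\end{equation}

We split $\C^{4L}$ into an even and an odd block, each equal to $(\C^2)^L$. The
vectors
$$
U_j:=(W_j^0,\dots,W_j^{L-1}),\qquad F_j:=(0,\dots,0,\ep W_j^L)
$$
are placed in the block with the parity of $j$. Let $\mathcal N$ act on each block
by $(w_0,\dots,w_{L-1})\mapsto(w_1,\dots,w_{L-1},0)$. Since
$\Delta_0W_j^p=z_j(W_j^p+\ep W_j^{p+1})$, we have
\begin{equation}\label{U}
\Delta_0U_j=z_j\bigl((I+\ep\mathcal N)U_j+F_j\bigr).
\end{equation}
For $r\in I_j$ define a linear form on $\C^{4L}$ by
$\ell_jw:=|W_j|^{-2}\,\ooo{W_j}\cdot w_0$. Here $w_0\in\C^2$ is the first entry of
$w$ in the block with the parity of $j$, and the dot is the bilinear product.
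Then $\ell_jU_j=1$ and $\ell_jU_{j\pm1}=0$.

\medskip
\noindent{\bf Fourth Step: joining the modes.}

Let $K_j^\pm$ be the closed third of the segment between $r_j$ and $r_{j\pm1}$ that
contains $r_{j\pm1}$. Choose $\chi_j,\zeta_j\in C_0^\infty((r_{j-1},r_{j+1}))$ such that
$$
\chi_j=1\ \mbox{ on }I_j\setminus(K_j^+\cup K_j^-),\qquad
\zeta_j=1\ \mbox{ on }\supp\chi_j,\qquad
|\chi_j^{(i)}|+|\zeta_j^{(i)}|\lesssim\jj^{2i}.
$$
Note that $\chi_{j\pm1}=1$ on $K_j^\pm$.

On $K_j^\pm$ the neighboring mode dominates. Indeed, with
$\ell=|r_{j\pm1}-r_j|$ we have there
$$
\va_j-\va_{j\pm1}\ge\tfrac19\bigl(4\jj^{2\nu}-\langle j\pm1\rangle^{2\nu}\bigr)\ell^2 .
$$
As $\langle j\pm1\rangle/\jj\to1$ for $|j|\to\infty$, there is $c_0>0$ such that,
for all $j$,
\begin{equation}\label{dom}
e^{\va_{j\pm1}-\va_j}\lesssim\exp(-c_0\jj^{2\nu-4})\qquad\mbox{on }K_j^\pm .
\end{equation}

Write $2\chi_j'\ppp_rU_j+\chi_j''U_j=R_j^++R_j^-$, with $R_j^\pm$ supported in
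$K_j^\pm$. Since $\jj^2\Lambda_j+\jj^4\lesssim|z_j|^{1-1/b}$, the third step gives
\begin{equation}\label{R}
|\ppp^\mu R_j^\pm|\lesssim|z_j|^{|\mu|+1-1/b}e^{-\va_j}.
\end{equation}
We define
\begin{align*}
Y&:=\sum_{j\in\Z}\chi_je^{z_jt}U_j,\qquad
\mathcal E_j^\pm:=z_{j\pm1}^{-1}e^{(z_j-z_{j\pm1})t}R_j^\pm\,\ell_{j\pm1},\\
B&:=I+\ep\mathcal N+\sum_{j\in\Z}\zeta_jF_j\,\ell_j
+\sum_{j\in\Z}(\mathcal E_j^++\mathcal E_j^-).
\end{align*}
At each point, at most two indices $j$ contribute to each sum, and none contributes
if $|r|\ge1$. So we can take $B_\infty=I+\ep\mathcal N$.

Only the modes $j-1$, $j$, $j+1$ are present on $I_j$. Therefore
$\ell_j\ppp_tY=\chi_jz_je^{z_jt}$ there. It follows that
$$
\zeta_jF_j\,\ell_j\ppp_tY=\chi_jz_je^{z_jt}F_j,\qquad
\mathcal E_j^\pm\ppp_tY=e^{z_jt}R_j^\pm .
$$
By \eqref{U}, for $|r|<1$,
$$
B\,\ppp_tY=\sum_je^{z_jt}\bigl(\chi_j\Delta_0U_j+R_j^++R_j^-\bigr)=\Delta_0Y .
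$$

\medskip
\noindent{\bf Fifth Step: completion of the proof.}

Since $L=mb+1$, \eqref{Wp} gives
$$
\Vert\zeta_jF_j\,\ell_j\Vert_{C^m}\lesssim|z_j|^{m-L/b}=|z_j|^{-1/b}.
$$
This tends to zero as $|j|\to\infty$, so the first series in $B$ converges in
$C^m_b$. It does not depend on $t$.

Next, $z_j-z_{j\pm1}$ is purely imaginary and $|z_{j\pm1}|\asymp|z_j|$. By
\eqref{Wp}, \eqref{dom} and \eqref{R},
\begin{equation}\label{E}
|\ppp_t^k\ppp^\mu\mathcal E_j^\pm|\lesssim
|z_j-z_{j\pm1}|^k\,|z_j|^{|\mu|-1/b}\exp(-c_0\jj^{2\nu-4}),
\end{equation}
with an implied constant independent of $k$. In particular
$|B-I|\le\ep+C\la^{-1/b}$. We now fix $\la$ so large that $|B-I|\le2\ep$. From here
on, constants may depend on $\la$.

By \eqref{nu}, $\jj^{b}\le X^\sigma$ with $X=\jj^{2\nu-4}$. Also
$X^{\sigma k}\le C^k(k!)^\sigma e^{c_0X/2}$. Hence \eqref{E} yields
$$
\Vert\ppp_t^k\mathcal E_j^\pm(t)\Vert_{C^m}\le
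C^{k+1}(k!)^\sigma\jj^{bm}\exp(-c_0\jj^{2\nu-4}/2)
$$
for all $t\in\R$. Summing over $j$ gives $B\in G^\sigma(\R;C^m_b)$.

Finally, $\va_j\ge\va\gtrsim\jj^{2\nu-2}$ on $I_j$. By \eqref{Wp}, the series for
$Y$ converges locally uniformly with all its derivatives. So $Y$ is smooth, and the
equation holds everywhere. At $r=0$ we have $\ell_0Y=e^{-\la t}\ne0$. This proves
Proposition \ref{model} and Theorem \ref{t2}. $\blacksquare$

\section{Null controllability}\label{S4}

Let \eqref{control} be parabolic. Denote by $\mathcal X$ the space of
$\phi\in H^{2,1}(Q)$ vanishing on $\ppp\OOO\times(0,T)$, and put
$$
P^*\phi:=-\ppp_t\phi-A^\top\Delta\phi+\sum_{i=1}^dA_i^\top\ppp_i\phi-A_0^\top\phi .
$$
With $\eta=S^{-1}\xi$ we have $S^{-1}A^\top\xi\cdot\xi=SA\eta\cdot\eta$. Thus,
after the change $t\mapsto T-t$, the operator $P^*$ has the form \eqref{sys} and
satisfies \eqref{H2} with the positive definite matrix $S^{-1}$. Lemma \ref{energy}
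below and Gronwall's inequality give, for $0\le t_1<t_2\le T$,
\begin{equation}\label{gron}
\begin{aligned}
&\Vert\phi(t_1)\Vert^2_{H^1_0(\OOO)}+\Vert\phi\Vert^2_{H^{2,1}(\OOO\times(t_1,t_2))}\\
&\qquad\le Ce^{C(t_2-t_1)}\left(\Vert\phi(t_2)\Vert^2_{H^1_0(\OOO)}
+\Vert P^*\phi\Vert^2_{L^2(\OOO\times(t_1,t_2))}\right).
\end{aligned}
\end{equation}
The same estimate holds uniformly for the convex combinations of $P^*$ and
$-\ppp_t-\Delta$. By the method of continuity, $\phi\mapsto(P^*\phi,\phi(T))$ is an
isomorphism of $\mathcal X$ onto $L^2(Q)\times H^1_0(\OOO)$.

Consequently, for $y_0\in H^{-1}(\OOO)$ and $v\in L^2(\omega\times(0,T))$ there is a
unique pair $(y,y(T))\in L^2(Q)\times H^{-1}(\OOO)$ such that
\begin{equation}\label{transp}
\langle y(T),\phi(T)\rangle+\int_Qy\cdot P^*\phi\,dxdt
=\langle y_0,\phi(0)\rangle+\int_{\omega\times(0,T)}v\cdot\phi\,dxdt
\end{equation}
for all $\phi\in\mathcal X$. This is our definition of the solution of
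\eqref{control}. Integration by parts shows that the usual weak solutions, for
coefficients regular enough to define them, satisfy \eqref{transp}.

\medskip
\noindent{\bf Proof of Theorem \ref{t3}.}

(a) Let $T_1:=\min\{1,T\}$, and let $\phi\in\mathcal X$ satisfy $P^*\phi=0$. Take
$t_1=0$ in \eqref{gron} and average over $t_2\in(T_1/3,2T_1/3)$. Then apply
Theorem \ref{t1} on $(0,T_1)$ with $\ep=T_1/3$. This gives
$$
\Vert\phi(0)\Vert_{H^1_0(\OOO)}\le
\exp(CT_1^{-\gamma})\Vert\phi\Vert_{L^2(\omega\times(0,T))}.
$$
So $\phi|_{\omega\times(0,T)}\mapsto-\langle y_0,\phi(0)\rangle$ is a well-defined
linear form on a subspace of $L^2(\omega\times(0,T))$. Its norm is at most
$\exp(CT_1^{-\gamma})\Vert y_0\Vert_{H^{-1}(\OOO)}$. Let $v$ represent it with the
same norm. By \eqref{transp}, $\langle y(T),\phi(T)\rangle=0$ for every
$\phi(T)\in H^1_0(\OOO)$. Hence $y(T)=0$.

(b) Take a ball $U\subset\OOO\setminus\ooo\omega$, and let $\widetilde A$ and $u$ be
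given by Theorem \ref{t2} with $\ep<1$. Put
$$
A(x,t):=\widetilde A(x,T-t)^\top,\qquad\phi(x,t):=u(x,T-t).
$$
Then \eqref{H2} holds with $S=I$. Moreover $\phi\in\mathcal X$, $P^*\phi=0$, and
$\phi=0$ in $\omega\times(0,T)$. For $y_0=\phi(0)$ and every control $v$,
\eqref{transp} gives
$$
\langle y(T),\phi(T)\rangle=\Vert\phi(0)\Vert^2_{L^2(\OOO)}>0 .
$$
Thus all reachable states lie in a closed affine hyperplane that does not contain
$0$. $\blacksquare$

\section{Proof of Lemma \ref{reg}}\label{S5}

\noindent{\bf First Step: an energy inequality.}

\begin{lem}\label{energy}
Assume \eqref{H2} and that the coefficients of $P$ are bounded by $K$. Let
$Q'=\OOO\times(t_1,t_2)\subset Q$, and let $w\in H^{2,1}(Q')$ vanish on
$\ppp\OOO\times(t_1,t_2)$. Put
$e(t):=\sum_{i=1}^d\int_\OOO S\ppp_iw\cdot\ppp_iw\,dx$. Then
$$
e(t_2)-e(t_1)+C^{-1}\Vert w\Vert^2_{H^{2,1}(Q')}\le
C\left(\Vert Pw\Vert^2_{L^2(Q')}+\Vert w\Vert^2_{L^2(Q')}\right).
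$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{energy}.}
By density we may assume that $w$ is smooth. All norms are in $L^2(Q')$. Since $S$
is symmetric,
\begin{align*}
-\int_{Q'}S\Delta w\cdot\ppp_tw\,dxdt
&=\tfrac12\bigl(e(t_2)-e(t_1)\bigr)\\
&\quad+\sum_{i=1}^d\int_{Q'}\Bigl((\ppp_iS)\ppp_iw\cdot\ppp_tw
-\tfrac12(\ppp_tS)\ppp_iw\cdot\ppp_iw\Bigr)dxdt .
\end{align*}
Multiply $Pw$ by $-S\Delta w$ and use \eqref{H2}. With Poincar\'e's inequality we get
$$
\tfrac12\bigl(e(t_2)-e(t_1)\bigr)+\chi\Vert\Delta w\Vert^2\le
C\Vert\Delta w\Vert\bigl(\Vert Pw\Vert+\Vert\nabla w\Vert\bigr)
+C\Vert\nabla w\Vert\bigl(\Vert\nabla w\Vert+\Vert\ppp_tw\Vert\bigr).
$$
Elliptic regularity gives
$\Vert w\Vert_{L^2(t_1,t_2;H^2(\OOO))}\le C\Vert\Delta w\Vert$. Moreover
$\Vert\ppp_tw\Vert\le\Vert Pw\Vert+C\Vert\Delta w\Vert$ and
$\Vert\nabla w\Vert^2\le\Vert w\Vert\,\Vert\Delta w\Vert$. Young's inequality
finishes the proof. $\blacksquare$

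If $w$ also vanishes near $t=0$ and $t=T$, the sign of $S$ is irrelevant, and
\begin{equation}\label{cpt}
\Vert w\Vert_{H^{2,1}(Q)}\le C\left(\Vert Pw\Vert_{L^2(Q)}+\Vert w\Vert_{L^2(Q)}\right).
\end{equation}

\medskip
\noindent{\bf Second Step: smoothness in time.}

Write $P=\ppp_t-\mathcal A(t)$. The operator norm of $\ppp_t^j\mathcal A$ from
$H^2(\OOO)$ to $L^2(\OOO)$ is at most $CK^j(j!)^\beta$. Suppose that
$u_0,\dots,u_k$ belong to $H^{2,1}$ locally in time and vanish on the lateral
boundary. Then
\begin{equation}\label{leib}
Pu_k=\sum_{j=1}^k\binom kj(\ppp_t^j\mathcal A)u_{k-j},
\end{equation}
and the time derivative of the right side is in $L^2$ locally in time. Apply
\eqref{cpt} to the time difference quotients of $u_k$, multiplied by a cut-off
function of $t$. The resulting bounds are uniform in the step, so $u_{k+1}$ has the
same properties. By induction,
$u\in C^\infty((0,T);H^2(\OOO)\cap H^1_0(\OOO))$.

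\medskip
\noindent{\bf Third Step: completion of the proof.}

Let $\theta(t):=\max\{0,1-\mathrm{dist}(t,J)/\delta\}$. Put
$X_{-1}:=\Vert u\Vert_{L^2(\OOO\times J^\delta)}$ and
$$
X_k:=\Vert\theta^{k+1}u_{k+1}\Vert_{L^2(Q)}
+\Vert\theta^{k+1}u_k\Vert_{L^2(0,T;H^2(\OOO))},\qquad k\ge0 .
$$
We apply \eqref{cpt} to $w=\theta^{k+1}u_k$. Both $\Vert w\Vert_{L^2(Q)}$ and
$\delta\Vert\theta'\theta^ku_k\Vert_{L^2(Q)}$ are at most $X_{k-1}$. By
\eqref{leib} and $\theta\le1$,
$$
X_k\le C_5\Bigl(\frac{k+1}\delta X_{k-1}
+\sum_{j=1}^k\binom kjK^j(j!)^\beta X_{k-j}\Bigr).
$$
Set $m_{-1}:=1$ and $m_k:=\prod_{i=1}^{k+1}R_0(i/\delta+i^\beta)$. By the first
inequality in \eqref{binom},
$$
\frac{k+1}\delta\,m_{k-1}\le\frac{m_k}{R_0},\qquad
\binom kj(j!)^\beta m_{k-j}\le R_0^{-j}m_k .
$$
Choose $R_0>K$ with $C_5\bigl(R_0^{-1}+\sum_{j\ge1}(K/R_0)^j\bigr)\le1$. Induction
then gives $X_k\le m_kX_{-1}$.

Let $i_0:=\delta^{-\gamma}$, so that $1/\delta=i_0^{\beta-1}$. Since
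$0<\beta-1\le1$,
$$
i/\delta+i^\beta=i^\beta\bigl(1+(i_0/i)^{\beta-1}\bigr)\le2i^\beta\max\{1,i_0/i\}.
$$
Moreover $\prod_{i\ge1}\max\{1,i_0/i\}\le e^{i_0}$ and
$((k+1)!)^\beta\le4^k(k!)^\beta$. Therefore
$$
m_k\le(8R_0)^{k+1}(k!)^\beta\exp(\delta^{-\gamma}).
$$
As $\theta=1$ on $J$, Lemma \ref{reg} follows with $R=8R_0$. $\blacksquare$

\end{document}
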